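# Lee–Yang measures: Zero-free regions and tree decay from the covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for random variables with the Lee–Yang property, the covariance matrix alone controls the zeroes of the Fourier transform and all the joint cumulants. The first zero of the characteristic function of the sum is at distance at least $1/\max_j\sum_k\sqrt{\mathrm{Cov}(X_j,X_k)}$ from the origin. The joint cumulants are bounded by sums over spanning trees weighted by powers of the covariances. Neither inequality involves the temperature, the geometry or the range of the interaction, and both have versions for strongly Rayleigh measures. We deduce:

- that the Yang–Lee edge of the planar Ising model has exact order $(\beta_c-\beta)^{15/8}$;
- the strong cluster property for the Ising, XY and Heisenberg ferromagnets, whenever their two-point function decays exponentially;
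- under the same hypothesis, the analyticity of the pressure with respect to every local polynomial perturbation;
- and Berry–Esseen estimates for all local polynomial observables of these models.

## 1 Introduction

### 1.1 Cumulants and the Lee–Yang property

Let $S=\sum_{j\in V}X_j$ be a finite sum of dependent real random variables, with variance $\sigma^2>0$. Féray, Méliot and Nikeghbali show in [FMN17, §4.1] that

$$|\kappa^{(r)}(S)|\le M\,r^{r-2}A^r\ \text{ for all }r\ge2\quad\Longrightarrow\quad d_{\rm Kol}\Big(\frac{S-\mathbb E S}{\sigma},\mathcal N(0,1)\Big)\le\frac{20\,MA^3}{\sigma^3}.\tag{1}$$

This is their estimate with parameters $(\frac12,M,A)$. They check its hypothesis by comparing joint cumulants with spanning trees. Given a symmetric non-negative matrix $w$ and indices $j_1,\dots,j_n\in V$, possibly repeated, set

$$\mathcal T_w(j_1,\dots,j_n)=\sum_{T}\prod_{\{a,b\}\in T}w_{j_aj_b},$$

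where $T$ runs over the trees with vertex set $[n]=\{1,\dots,n\}$.

**Definition 1** ([FMN17, §5.2]). A matrix $w$ with unit diagonal is a *$C$-uniform weighted dependency graph* for $(X_j)_{j\in V}$ if $|\kappa(X_{j_1},\dots,X_{j_n})|\le C^n\,\mathcal T_w(j_1,\dots,j_n)$ for all $n$ and all indices.

On $\mathbb Z^d$, with exponentially decreasing weights, this is the *strong cluster property* of Duneau, Iagolnitzer and Souillard [DIS73, DIS74]. It consists of infinitely many estimates with a single constant. For the Ising model in zero field, it is available in [FMN17, §5.3] only at very high temperature. The two-point function, in contrast, is often understood up to the critical point. Our purpose is to show that the estimate for $n=2$ implies all the others in the two classes of measures defined below.

Let $\mathbb H$ be the open upper half-plane. A polynomial is *stable* if it has no zero in $\mathbb H^V$, and *real stable* if moreover its coefficients are real. The Laguerre–Pólya class $\mathcal{LP}(V)$ consists of the non-zero locally uniform limits, on $\mathbb C^V$, of real stable polynomials.

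**Definition 2.** A family $(X_j)_{j\in V}$ is a *Lee–Yang family* if $F(y)=\mathbb E[e^{i\sum_j y_jX_j}]$ belongs to $\mathcal{LP}(V)$. A family with values in $\{0,1\}$ is *strongly Rayleigh* if $F(y)=\mathbb E[\prod_j(1+y_jX_j)]$ is real stable.

The first class contains the spins of every zero-field Ising or $\phi^4$ ferromagnet, and one component of the spins of every XY or Heisenberg ferromagnet (see [LY52, LS81] and Section 5.1). The second contains the determinantal measures with Hermitian kernel, and the symmetric exclusion process started from a product measure [BBL09].

### 1.2 Results and outline of the paper

We describe the results for Lee–Yang families, and write $c_{jk}=\mathrm{Cov}(X_j,X_k)$. In Section 2 we prove that the characteristic function of $S$ has no zero in the disc

$$|t|<\frac1D,\qquad D=\max_j\sum_k\sqrt{c_{jk}}$$

(Theorem 6). The Kolmogorov distance is therefore at most $20D/\sigma$ (Corollary 7).

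Section 3 contains a correlation inequality for all orders (Theorem 9). Its simplest form is

$$\kappa(X_{j_1},\dots,X_{j_n})^2\le(n-1)!\,\Big(\sum_{a<b}c_{j_aj_b}\Big)\,\mathcal T_c(j_1,\dots,j_n).$$

From a variant of it, we deduce that a bound on $\max_j\sum_kc_{jk}^{\gamma}$ for some $\gamma<\frac12$ produces a uniform weighted dependency graph of bounded weighted degree (Theorem 10). This is false for every $\gamma>\frac12$ (Example 11). In Section 4 we pass from linear to polynomial observables, for any bounded field with the strong cluster property.

Section 5 is devoted to ferromagnets.

- **The massive phase.** For the $O(N)$ model with $N\le3$, exponential decay of the two-point function implies the strong cluster property, the analyticity of the pressure and Berry–Esseen estimates (Theorem 16). Deducing decay from the absence of zeroes is classical [PL74, DIS74], and this settles the case of a non-zero field [FR17]. We go in the opposite direction.

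  For the Ising model, Lebowitz obtained smoothness of the pressure from decay [Leb72], and analyticity for all $\beta<\beta_c$ is due to Ott [Ott20]. Analyticity in the disordered phase of the XY model was recently obtained by D'Alimonte and Lammers [DL26]. Our argument needs no monotonicity. To our knowledge it is the first that covers the Heisenberg model. For that model the decay remains a hypothesis: we do not determine the temperatures at which it holds.

- **The Yang–Lee edge.** Below $\beta_c$, the zeroes of the Ising partition function stay away from $h=0$; see [Ott20, JN24]. In dimension two, scaling theory predicts a gap of order $(\beta_c-\beta)^{15/8}$, a prediction studied numerically since [KG71]. We prove it in Theorem 18. The upper bound follows quickly from known exponents. The lower bound appears to be new.

- **The speed of convergence.** Normal approximation of the magnetization for subcritical Ising models is studied in [GP26, LSXX26]. In particular, Garoni and Perez obtain the rate $|\Delta|^{-1/2}$ for every $\beta<\beta_c$. In the plane, we obtain the bound $C(\beta_c-\beta)^{-1}|\Delta|^{-1/2}$, uniformly up to the critical point.

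### 1.3 Stable polynomials and their cumulants

We refer to [Wag11] for background. If $F\in\mathcal{LP}(V)$, $x\in\mathbb R^V$ and $F(x)\neq0$, set

$$\kappa_x(j_1,\dots,j_n)=\partial_{j_1}\cdots\partial_{j_n}\log F(x),\qquad c_{jk}(x)=-\kappa_x(j,k),\qquad c_{jk}=c_{jk}(0).$$

For a Lee–Yang family, $\kappa_0(j_1,\dots,j_n)=i^n\kappa(X_{j_1},\dots,X_{j_n})$, so $c$ is the covariance matrix. For a strongly Rayleigh family, $\kappa_0$ is the joint cumulant when the indices are distinct. In that case $c_{jk}=-\mathrm{Cov}(X_j,X_k)$ for $j\ne k$, and $c_{jj}=(\mathbb EX_j)^2$.

We write $\partial_B=\prod_{j\in B}\partial_j$, and $\|\cdot\|$ for the sup norm. A polynomial is *multi-affine* if it has degree at most one in each variable. The following facts are standard.

**Lemma 3.** *Let $F\in\mathcal{LP}(V)$ and $x\in\mathbb R^V$ with $F(x)\ne0$.*

1. *$F$ has no zero in $\mathbb H^V\cup(-\mathbb H)^V$. If $v_1,\dots,v_n\in\mathbb R_+^V$, then $t\mapsto F(x+\sum_a t_av_a)$ belongs to $\mathcal{LP}([n])$.*
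2. *Given $j_1,\dots,j_n$, there is a real stable multi-affine polynomial $P$ with $P(0)=1$ and $\partial_B\log P(0)=\kappa_x(j_a,\,a\in B)$ for all non-empty $B\subset[n]$.*
3. *One has $c_{jk}(x)\ge0$.*

*Proof.* The first item follows from Hurwitz's theorem.

If a polynomial $p$ in one variable has no zero in $\mathbb H\cup\{0\}$, its factorization gives

$$\operatorname{Im}\frac{p'(0)}{p(0)}\le0,\tag{2}$$

so $p(0)+tp'(0)$ has no zero in $\mathbb H$. Apply this to each variable in turn, with the others fixed in $\mathbb H$. We find that a real stable polynomial that does not vanish at $0$ remains stable when all monomials divisible by a square are deleted. By passing to the limit, the multi-affine part $P$ of $F(x+\sum_at_ae_{j_a})/F(x)$ is real stable. It has the required derivatives.

Finally, take $n=2$ and write $P=1+\alpha t_1+\beta t_2+\delta t_1t_2$. Inequality (2) in the variable $t_1$, with $t_2=i$, reads $\alpha\beta-\delta\ge0$. This is the third item. ∎

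## 2 Zero-free regions

We first bound the third derivatives of $\log F$ in terms of the second ones, at every real point. We then read this bound as a differential inequality for the matrix $(\sqrt{c_{jk}(x)})_{j,k}$.

### 2.1 Elimination of one variable

**Lemma 4.** *Let $P$ be real stable and multi-affine in $n\ge3$ variables, with $P(0)=1$. Set $\kappa_B=\partial_B\log P(0)$ and $c_{ab}=-\kappa_{\{a,b\}}$. There are real stable multi-affine polynomials $(P_t)_{t\in\mathbb R}$ in the first $n-1$ variables, with $P_t(0)=1$, such that:*

1. *$f(t)=\partial_{[n-1]}\log P_t(0)$ is a real polynomial of degree at most $n-1$, and $f'(0)=\kappa_{[n]}$;*
2. *for $a<b<n$,*

$$-\partial_a\partial_b\log P_t(0)=c_{ab}-t\,\kappa_{\{a,b,n\}}+t^2c_{an}c_{bn}.\tag{3}$$

*Consequently, in the setting of Lemma 3 and for all $j,k,l\in V$,*

$$\kappa_x(j,k,l)^2\le4\,c_{jk}(x)\,c_{jl}(x)\,c_{kl}(x).\tag{4}$$

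*Proof.* Write $P=Q+y_nR$ and $r=R(0)$, and set $P_t=(1-tr)Q+tR$. Then $P_t(0)=1$. If $tr\neq1$, then $P_t$ is a multiple of a real specialization of $P$, so it is stable. The remaining value of $t$ follows by continuity.

The function $u=R/Q-r$ vanishes at $0$, and $\partial_Bu(0)=\kappa_{B\cup\{n\}}$ for non-empty $B\subset[n-1]$. Both items now follow by expanding

$$\log P_t=\log Q+\log(1+tu).$$

By Lemma 3, the quadratic polynomial (3) is non-negative on $\mathbb R$, so its discriminant is non-positive. Applying this to the polynomial of Lemma 3(2) for the indices $j,k,l$ gives (4). ∎

**Remark 5.** The non-negativity of (3) is the easy half of Brändén's criterion for stability [Brä07]. Its discriminant is Cayley's hyperdeterminant written in terms of cumulants [SZ13].

### 2.2 A Riccati inequality

Let $a(x)$ be the matrix with entries $\sqrt{c_{jk}(x)}$, and let $a=a(0)$. Powers of matrices are matrix powers, and inequalities between matrices are entrywise.

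**Theorem 6.** *Let $F\in\mathcal{LP}(V)$ with $F(0)=1$. Assume that $\sum_k\sqrt{c_{jk}}\le D$ for every $j$, with $D>0$.*

1. *If $x\in\mathbb R^V$ and $\|x\|<1/D$, then $F(x)>0$ and*

$$a(x)\le\sum_{i\ge0}\|x\|^i\,a^{i+1}.\tag{5}$$

2. *If $z\in\mathbb C^V$ and $\|z\|<1/(2D)$, then $F(z)\neq0$.*
3. *If $\|z\|\le1/(16D)$, then $|\log F(z)-z\cdot\nabla F(0)|\le2|V|$.*

*Proof.* Set $r=\|x\|$. As long as $F$ has no zero on the segment $[0,sx]$, inequality (4) gives

$$\Big|\frac{d}{ds}c_{jk}(sx)\Big|\le2r\,a_{jk}(sx)\sum_la_{jl}(sx)\,a_{lk}(sx).$$

Integrating the derivative of $\sqrt{c_{jk}+\eta}$ and letting $\eta\downarrow0$, we obtain

$$a(sx)\le a+r\int_0^sa(ux)^2\,du.$$

The series $\bar a(s)=\sum_i(rs)^ia^{i+1}$ converges for $s\le1$ and satisfies this relation with equality. Let $e(s)$ be the entrywise positive part of $a(sx)-\bar a(s)$. Then

$$e(s)\le r\int_0^s\big(a(ux)\,e(u)+e(u)\,\bar a(u)\big)\,du,$$

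so $e=0$ by Gronwall's lemma. The second derivative of $s\mapsto\log F(sx)$ thus stays bounded up to a possible first zero in $[0,1]$. Hence there is no such zero, and the first item is proved.

For the second item we use an analytic disc, as in proofs of the edge-of-the-wedge theorem. Suppose that $2\|z\|<\rho<1/D$, and set

$$y(\lambda)=\rho\lambda\,\mathbf 1+(1-\lambda^2)z .$$

When $|\lambda|=1$, we have $\operatorname{Im}y_j(\lambda)=(\operatorname{Im}\lambda)(\rho-2\operatorname{Re}(\lambda z_j))$. Therefore $y(\lambda)$ lies in $\mathbb H^V\cup(-\mathbb H)^V$ or equals $\pm\rho\mathbf 1$, and $F(y(\lambda))\ne0$. The same holds with $z$ replaced by $sz$, for $s\in[0,1]$. By the argument principle, $F\circ y$ has as many zeroes in the unit disc as $\lambda\mapsto F(\rho\lambda\mathbf 1)$, which has none. In particular, $F(z)=F(y(0))\ne0$.

For the third item, we may assume that $\nabla F(0)=0$, after multiplying $F$ by the exponential of a real linear form. Take $\rho=1/(4D)$ and $\|z\|<1/(8D)$. For $|\lambda|=1$, write $y(\lambda)=x+iv$. Then $\|x\|,\|v\|\le1/(2D)$, and the coordinates of $v$ have the same sign. By (5), the row sums of $c(sx)$ are at most $4D^2$ for $s\in[0,1]$. Taylor's formula gives $\log F(x)\le|V|/2$.

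A real-rooted polynomial $p(s)=p(0)\prod_k(1+u_ks)$ satisfies

$$|p(i)|\le|p(0)|\,e^{\frac12\sum u_k^2}=|p(0)|\,e^{-\frac12(\log p)''(0)}.$$

Passing to the limit, we get $|F(x+iv)|\le F(x)\exp(\frac12v^{\mathsf T}c(x)v)\le e^{|V|}$. The maximum principle yields $|F(z)|\le e^{|V|}$. We conclude with the Borel–Carathéodory inequality on complex lines through $0$. ∎

### 2.3 Bounds on the Kolmogorov distance

The deduction of normal approximation from the location of the zeroes is classical; see [New75, LPRS16].

**Corollary 7.** *Let $S$ be the sum of a Lee–Yang family, with variance $\sigma^2>0$, and let $D$ be as in Theorem 6. Then $|\kappa^{(r)}(S)|\le(r-1)!\,\sigma^2D^{r-2}$ for $r\ge2$, and*

$$d_{\rm Kol}(S/\sigma,\mathcal N(0,1))\le20\,D/\sigma .$$

*Proof.* The characteristic function of $S$ is even and belongs to the Laguerre–Pólya class. Hence

$$\mathbb E[e^{itS}]=e^{-bt^2}\prod_k\Big(1-\frac{t^2}{\alpha_k^2}\Big),\qquad b\ge0,\quad\sigma^2=2b+2\sum_k\alpha_k^{-2},\tag{6}$$

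and $\alpha_k\ge1/D$ by Theorem 6. The odd cumulants vanish, and $|\kappa^{(r)}(S)|=2(r-1)!\sum_k\alpha_k^{-r}$ for even $r\ge4$. It remains to apply (1) with $M=\sigma^2/D^2$ and $A=D$. ∎

## 3 Cumulants and spanning trees

Lemma 4 expresses a cumulant of order $n$ as the derivative of a polynomial whose real values are cumulants of order $n-1$. We can therefore argue by induction, with inequalities of Bernstein type. This requires a majorant that is log-concave and behaves well when an edge is subdivided.

### 3.1 Weighted graphs and determinants

For weights $w=(w_{ab})_{1\le a<b\le n}$, let $\mathcal T_n(w)$ be the sum over spanning trees of the product of the weights. Set

$$U_n(w)=\mathcal T_n(w)\sum_{a<b\le n}w_{ab}.$$

**Lemma 8.** *If $w$ is positive and $w'$ is non-negative, then*

$$U_n(w')\le U_n(w)\Big(\frac1n\sum_{a<b\le n}w'_{ab}\,\frac{\partial\log U_n}{\partial w_{ab}}(w)\Big)^{n}.\tag{7}$$

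*Moreover, for $n\ge3$,*

$$\sum_{a<b<n}w_{an}w_{bn}\,\frac{\partial U_{n-1}}{\partial w_{ab}}(w)\le U_n(w).\tag{8}$$

*Proof.* By Kirchhoff's theorem, $U_n(w)=\det\mathcal L(w)$, where $\mathcal L(w)$ is the direct sum of the reduced Laplacian and the $1\times1$ block $\sum w_{ab}$. This matrix has size $n$, is linear in $w$, and is positive semidefinite. Inequality (7) is the arithmetic–geometric inequality for the eigenvalues of $\mathcal L(w)^{-1}\mathcal L(w')$.

The sum $\sum w_{an}w_{bn}\,\partial\mathcal T_{n-1}/\partial w_{ab}$ enumerates the trees in which $n$ has degree two. The product $\mathcal T_{n-1}\sum_aw_{an}$ enumerates those in which $n$ is a leaf. By Leibniz's rule, the left side of (8) is therefore at most

$$\mathcal T_n\sum_{a<b<n}w_{ab}+\mathcal T_{n-1}\Big(\sum_{a<n}w_{an}\Big)^2\le U_n.\qquad∎$$

### 3.2 The tree inequality

**Theorem 9.** *Let $F\in\mathcal{LP}(V)$ and $x\in\mathbb R^V$ with $F(x)\ne0$. Let $n\ge2$ and $j_1,\dots,j_n\in V$. For $q\in(0,1)\cup\{2\}$, set $w_{ab}=c_{j_aj_b}(x)^{q/2}$. Then*

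$$|\kappa_x(j_1,\dots,j_n)|^q\le M_n\,\Big(\sum_{a<b}w_{ab}\Big)\sum_T\prod_{\{a,b\}\in T}w_{ab},$$

*with $M_n=(n-1)!$ if $q=2$, and $M_n=\big(e/\cos\frac{\pi q}2\big)^{n-2}$ if $q<1$.*

*Proof.* By Lemma 3, it suffices to bound $\kappa_{[n]}$ for a real stable multi-affine polynomial $P$ with $P(0)=1$. For $n=2$ there is equality.

Let $n\ge3$, set $\nu=n-1$, and take $P_t$ and $f$ from Lemma 4. We redefine $w_{ab}=c_{ab}^{q/2}+\eta$ with $\eta>0$, and let $\eta\downarrow0$ at the end. Put

$$W=M_\nu U_\nu(w),\qquad\Gamma=\sum_{a<b<n}w_{an}w_{bn}\frac{\partial\log U_\nu}{\partial w_{ab}}(w)>0 .$$

By (8), $W\Gamma\le M_\nu U_n(w)$. By Euler's identity, $\sum w_{ab}\,\partial\log U_\nu/\partial w_{ab}=\nu$.

*The case $q=2$.* By (4), the quadratic polynomial

$$w'_{ab}(t)=w_{ab}-t\kappa_{\{a,b,n\}}+t^2w_{an}w_{bn}$$

is positive on $\mathbb R$, and it dominates (3). The induction hypothesis for $P_t$ and inequality (7) give $f(t)^2\le W\,h(t)^\nu$, where $h$ is a positive quadratic polynomial with $h(0)=1$ and leading coefficient $\Gamma/\nu$. Write $h(t)=|1+\omega t|^2$, with $\omega\notin\mathbb R$ and $|\omega|^2=\Gamma/\nu$.

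The form $s^\nu f(t/s)$ is then bounded by $\sqrt W$ on the unit circle of the Euclidean norm $|s+\omega t|$. Kellogg's inequality [Kel28] states that a real form of degree $\nu$ bounded by $1$ on a Euclidean unit sphere has gradient of norm at most $\nu$ there. Hence

$$f'(0)^2\le\nu^2|\omega|^2W=\nu W\Gamma\le\nu M_\nu U_n(w).$$

*The case $q<1$.* By (4), the square root of (3) is at most $\sqrt{c_{ab}}+|t|\sqrt{c_{an}c_{bn}}$. The weights attached to $P_t$ are therefore at most $w_{ab}+|t|^qw_{an}w_{bn}$. The induction hypothesis and (7) give, for real $t$,

$$|f(t)|^q\le W\big(1+\Gamma|t|^q/\nu\big)^\nu\le We^{\Gamma|t|^q}.$$

Set $\Gamma'=\Gamma/\cos\frac{\pi q}2$. The function

$$q\log|f(t)|-\log W-\Gamma'\operatorname{Re}\big((-it)^q\big)$$

is subharmonic in $\mathbb H$, is non-positive on $\mathbb R$, and tends to $-\infty$ at infinity. It is thus non-positive. Since $f$ is real, $|f(t)|^q\le We^{\Gamma'|t|^q}$ on all of $\mathbb C$. Cauchy's estimate on the circle $|t|^q=1/\Gamma'$ gives

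$$|f'(0)|^q\le eW\Gamma'\le\frac{e}{\cos\frac{\pi q}2}\,M_\nu U_n(w).\qquad∎$$

### 3.3 Uniform weighted dependency graphs

Theorem 9 with $q<1$ overestimates the factorials produced by repeated indices. To correct this, we apply it to distinct indices only, but at every real point near the origin.

**Theorem 10.** *Let $F\in\mathcal{LP}(V)$ with $F(0)=1$, and let $q\in(0,1)$. Assume that the matrix $b=(c_{jk}^{q/2})_{j,k}$ has row sums at most $D$, with $D\ge1$. The matrix*

$$\bar b=\sum_{i\ge0}(2D)^{-i}\,b^{i+1}$$

*has row sums at most $2D$. Let $w$ be $\bar b$ with its diagonal entries replaced by $1$. There is a constant $C=C(q,D)$ such that, for all $n\ge2$ and all indices,*

$$|\kappa_0(j_1,\dots,j_n)|\le C^n\,\mathcal T_w(j_1,\dots,j_n).$$

*If $F$ comes from a Lee–Yang or strongly Rayleigh family, then $w$ is a $C$-uniform weighted dependency graph for this family.*

*Proof.* Set $r=(2D)^{-1/q}$. The row sums of $a$ are at most $D^{1/q}\le1/(2r)$. By (5) and the subadditivity of $u\mapsto u^q$,

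$$c_{jk}(x)^{q/2}\le\bar b_{jk}\qquad\text{for real }x\text{ with }\|x\|\le r.$$

Let $B\subset V$ be a set of cardinality $s\ge1$. Restrict $F$ to $\mathbb C^B$ and set

$$g(z)=\partial_B\big(\log F(z)-z\cdot\nabla F(0)\big).$$

Theorem 6(3) and Cauchy's estimate give $|g(z)|\le2s(16/r)^s$ for $\|z\|\le r/16$. Put $\tau=(2D)^{1-s}\mathcal T_w(B)$. By rooting the trees and summing over the parent of each vertex, one sees that $\tau\le1$, with equality if $s=1$. Using Theorem 9 when $s\geq2$, we find $K=K(q,D)$ such that, on the polydisc $\|z\|\le r/16$,

$$|g|\le K^s\ \text{ everywhere},\qquad|g|\le K^s\tau^{1/q}\ \text{ at real points}.$$

Choose $R=R(q)>1$ so that, in the half-disc $\mathbb H\cap\{|\zeta|<R\}$, the diameter has harmonic measure at least $q$ when seen from $i$. Let $\varepsilon=r/(16(1+R))$. For $z=x+iv$ with $\|z\|\le\varepsilon$, apply the two-constants theorem to $\zeta\mapsto g(x+\zeta v)$. It gives

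$$|g(z)|\le K^s\tau\le K^s\,\mathcal T_w(B).\tag{9}$$

Consider now a list of $n\ge2$ indices with support $B$, in which $j$ occurs $k_j$ times. By (9) and Cauchy's estimate,

$$|\kappa_0(j_1,\dots,j_n)|\le C^n\,\mathcal T_w(B)\prod_{j\in B}(k_j-1)!\,.$$

One obtains a tree on $[n]$ by choosing a tree on the copies of each $j$, in at least $(k_j-1)!$ ways, and then a tree on the first copies. The right side is therefore at most $C^n\mathcal T_w(j_1,\dots,j_n)$.

This also settles the case of Lee–Yang families, which are centered. For a strongly Rayleigh family, the cumulant generating function is $\Phi(t)=\log F((e^{t_j}-1)_j)$, and $\|\nabla F(0)\|\le1$. So (9) gives $|\partial_B\Phi(t)|\le(2K+2)^s\mathcal T_w(B)$ for $t\in\mathbb C^B$ with $\|t\|\le\varepsilon/2$, and we conclude in the same way. ∎

**Example 11.** Let $X_1,\dots,X_n$ be the spins at the leaves of an Ising star whose couplings have hyperbolic tangent $u$. Then $c_{jk}=u^2$ for $j\ne k$, and

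$$\mathbb E[e^{itS}]=\operatorname{Re}(\cos t+iu\sin t)^n.$$

When $nu\to\infty$, the first zero is equivalent to $\pi/(2D)$, with $D=1+(n-1)u$. So Theorem 6(1) is sharp up to the factor $\pi/2$.

If $u=n^{-1/q}$ with $q>1$, then $\sum_kc_{jk}^{q/2}\le2$, while the first zero tends to $0$. A uniform weighted dependency graph with bounded constant and degree would give a fixed zero-free disc. Hence Theorem 10 fails for $q>1$. We leave the case $q=1$ open.

Finally, for even $n$, $|\kappa(X_1,\dots,X_n)|=u^n|(\log\cos)^{(n)}(0)|\ge(n-1)!\,(2u/\pi)^n$. So Theorem 9 with $q=2$ is sharp up to a factor $C^n$.

## 4 Polynomial observables

In this section, $\Lambda$ is a finite subset of $\mathbb Z^d$, with the sup distance. The variables $S_x^\alpha$, $x\in\Lambda$, are real and bounded by $1$. We assume only the strong cluster property: for some $C,m>0$,

$$|\kappa(S^{\alpha_1}_{x_1},\dots,S^{\alpha_n}_{x_n})|\le C^n\sum_T\prod_{\{a,b\}\in T}e^{-m|x_a-x_b|}\quad\text{for all }n\text{ and all indices}.\tag{10}$$

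A *$(p,R)$-observable at $x$* is a polynomial of degree at most $p$ in the variables $S^\alpha_y$ with $|y-x|\le R$, whose complex coefficients have moduli summing to at most $1$.

**Theorem 12.** *There is $\varepsilon=\varepsilon(d,C,m,p,R)>0$ such that, for any $\Delta\subset\Lambda$ and any $(p,R)$-observables $f_x$ at the sites $x\in\Delta$, the function*

$$Z(\lambda)=\mathbb E\Big[\exp\Big(\lambda\sum_{x\in\Delta}f_x\Big)\Big]$$

*has no zero in the disc $|\lambda|<\varepsilon$.*

The difficulty is that (10) charges about $(pk)!$ for the power $f_x^k$, whereas the exponential series only supplies $1/k!$. We shall group the sites into islands, in the spirit of the multiscale method of Fröhlich and Spencer [FS82]. The factorials of all islands but the largest will be paid for by their mutual distances. Those of the largest will be reduced by using boundedness.

We may assume that the $f_x$ have no constant term. Constants below depend only on $d,C,m,p,R$. A *configuration* is an element $\mathbf k\in\mathbb N^\Delta$. For a subset $Y$ of its support, set

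$$\mu_x=k_x\log(ek_x)\ge1,\qquad\mu(Y)=\sum_{x\in Y}\mu_x,\qquad g_Y=\prod_{x\in Y}f_x^{k_x}.$$

We call $\mu(Y)$ the *size* of $Y$. Note that $|g_Y|\le1$. For disjoint non-empty sets $Y_1,\dots,Y_s$, let $\ell$ be the minimum of $\sum_{\{i,j\}\in T}\mathrm{dist}(Y_i,Y_j)$ over the trees $T$ on $[s]$.

### 4.1 Cumulants of products

**Lemma 13.** *There is a constant $A\ge1$ such that*

$$|\kappa(g_{Y_1},\dots,g_{Y_s})|\le\min\Big(e^{A\sum_{i\ge1}\mu(Y_i)-m\ell/2},\ e^{A\sum_{i\ge2}\mu(Y_i)}\Big).$$

*Proof.* Write $g_i=g_{Y_i}$. We prove the first bound together with

$$\sum_{\pi}\prod_{I\in\pi}|\kappa(g_i,\,i\in I)|\le e^{A\sum_{i}\mu(Y_i)},\tag{11}$$

where $\pi$ runs over the partitions of $[s]$.

By multilinearity, we may replace each copy of each $f_x$ by a monomial. Call its factors *legs*, and attach them to the site $x$. There are $n_x\le pk_x$ legs at $x$, and $n=\sum_xn_x$ in total.

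By the Leonov–Shiryaev formula [LS59], a cumulant of products is a sum of products of cumulants of legs. The sum runs over the partitions of the legs that connect all the products. We bound each cumulant of legs by (10). Replacing the true positions of the legs by their attachment sites costs at most $e^{2mR}$ per edge. Thus the left side of (11) is at most $C_1^n\sum_{\mathcal F}e^{-m|\mathcal F|}$, where $\mathcal F$ runs over the forests on the legs and $|\mathcal F|$ is the total length. Only forests with $|\mathcal F|\ge\ell$ contribute to $\kappa(g_1,\dots,g_s)$.

Encode a forest by sending each leg to its parent, and one root per tree to itself. With $N_x=\sum_yn_ye^{-m|x-y|/2}$, this gives

$$\sum_{\mathcal F}e^{-m|\mathcal F|/2}\le\prod_xN_x^{n_x}\le\prod_xn_x^{n_x}e^{N_x}\le C_2^n\prod_x(pk_x)^{pk_x}.$$

The first bound and (11) follow.

For the second bound, differentiate the quotient $\mathbb E[g_1e^{\sum_{i\ge2}t_ig_i}]\big/\mathbb E[e^{\sum_{i\ge2}t_ig_i}]$ once in each variable at $0$:

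$$\kappa(g_1,\dots,g_s)=\sum_{J\subset\{2,\dots,s\}}\mathbb E\Big[\prod_{i\notin J}g_i\Big]\sum_{\pi\text{ partition of }J}(-1)^{|\pi|}\prod_{I\in\pi}\kappa(g_i,\,i\in I).$$

The expectations have modulus at most $1$, and the inner sums are bounded by (11). Increasing $A$ by $1$ absorbs the number $2^{s-1}$ of sets $J$. ∎

### 4.2 Decomposition into islands

Set $\theta=1/(4A)$ and $L=\max(1,16A/(\theta m))$. Two sets are *separated* if

$$\mathrm{dist}(Y,Y')>2L\min(\mu(Y),\mu(Y'))^4.$$

Start from the singletons of the support of $\mathbf k$, and merge non-separated classes for as long as possible. Enlarging two non-separated sets leaves them non-separated. So the final partition is the unique finest partition into pairwise separated sets.

We call its classes, equipped with their multiplicities, the *islands* of $\mathbf k$. The mergers that build an island take place inside it. Hence any collection of pairwise separated islands is exactly the set of islands of its sum.

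**Lemma 14.**

1. *An island $Y$ has a spanning tree whose edge lengths have sum at most $L\mu(Y)^4$ and product at most $\prod_{x\in Y}32L\mu_x^4$.*
2. *If $Y_1,\dots,Y_s$ are the islands of a configuration, in order of decreasing size, then $\sum_{i\ge2}\mu(Y_i)\le4\ell/L$.*

*Proof.* When two classes of sizes $u\le v$ merge, join them by an edge of length at most $2Lu^4$. Since $(u+v)^4\ge u^4+v^4+2u^4$, the bound on the sum follows by induction. Since $\frac{u}{(2u)(2v)}\le\frac1{2(u+v)}$, the product of the numbers $u$ over all mergers is at most $(2\mu(Y))^{-1}\prod_x2\mu_x$, again by induction. This proves the first item.

Define the length of a path of distinct islands as the sum of the distances between consecutive ones. We claim that a path with two distinct endpoints, the smaller of which has size $t$, has length at least $Lt^2$.

Take a counterexample with the fewest islands, and let $t_1\ge t_2\ge\cdots$ be the sizes of its interior islands. The $k$ largest of them cut the path into $k+1$ shorter paths, which satisfy the claim. Hence $(k+1)\min(t,t_k)^2<t^2$, so $t_k^4\le t^4/(k+1)^2$. By the first item, an island of size $t_k$ has diameter at most $Lt_k^4$. The distance between the endpoints is therefore at most

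$$Lt^2+Lt^4\sum_{k\ge1}(k+1)^{-2}\le2Lt^4.$$

This contradicts their separation and proves the claim.

Now walk around a tree that realizes $\ell$. For $2\le k\le s$, the tree paths between cyclically consecutive islands among $Y_1,\dots,Y_k$ have total length at most $2\ell$. So $kL\mu(Y_k)^2\le2\ell$. If $s\ge2$, this gives $s\le2\ell/L$, and

$$\sum_{k=2}^s\mu(Y_k)\le\sqrt{2\ell/L}\cdot2\sqrt s\le4\ell/L.\qquad∎$$

### 4.3 The polymer expansion

*Proof of Theorem 12.* Call a non-zero configuration a *polymer*. If $\mathbf k$ has support $X$ and islands $Y_1,\dots,Y_s$, give it the activity

$$z(\mathbf k)=\kappa(g_{Y_1},\dots,g_{Y_s})\prod_{x\in X}\frac{\lambda^{k_x}}{k_x!}.$$

Two polymers are *compatible*, written $\mathbf k\sim\mathbf k'$, if each island of one is separated from each island of the other. Expand the exponential in $Z$, and apply the moment–cumulant formula to the islands of each term. We get the absolutely convergent expansion

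$$Z(\lambda)=\sum_{\{\mathbf k_1,\dots,\mathbf k_r\}\text{ pairwise compatible}}\ \prod_iz(\mathbf k_i).$$

Take the geometric mean of the two bounds of Lemma 13, with exponents $\theta$ and $1-\theta$ and with $Y_1$ the largest island. By Lemma 14(2) and the choice of $L$,

$$|\kappa(g_{Y_1},\dots,g_{Y_s})|\le\exp\Big(\frac{\mu(Y_1)}4+\frac{4A\ell}{L}-\frac{\theta m\ell}2\Big)\le\exp\Big(\frac{\mu(X)}4-\frac{\theta m\ell}4\Big).$$

Join the trees of Lemma 14(1) by edges of total length $\ell$. This gives a spanning tree $T$ of $X$ with

$$e^{-\theta m\ell/4}\le K^{|X|}\prod_{x\in X}\mu_x^{4(d+1)}\prod_{e\in T}|e|^{-d-1}.$$

Here and below, $K$ is a constant that may change from line to line. We also have $1/k_x!\le e^{2k_x-\mu_x}$ and $\mu_x^{4(d+1)}\le Ke^{\mu_x/4}$. Therefore

$$|z(\mathbf k)|\le(K|\lambda|)^{\sum_xk_x}\,e^{-\mu(X)/2}\sum_{T\text{ tree on }X}\ \prod_{e\in T}|e|^{-d-1}.$$

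Suppose that $\mathbf k'$, with support $X'$, is incompatible with $\mathbf k$. Then there are $x\in X$ and $x'\in X'$ with $|x-x'|\le2L\mu(X')^4$, so

$$e^{-\mu(X')/2}\le K(1+|x-x'|)^{-d-1}.$$

We sum over $x$, over $x'$, over the multiplicities, and then over the sets $X'\ni x'$ of cardinality $n$ with Cayley's formula. For $|\lambda|<\varepsilon$ small enough,

$$\sum_{\mathbf k'\not\sim\mathbf k}|z(\mathbf k')|\,e^{|X'|}\le K|X|\sum_{n\ge1}\frac{n^{n-2}}{(n-1)!}(K|\lambda|)^n\le|X|.$$

This is the Kotecký–Preiss condition [KP86]. It implies that the partition function of every finite family of polymers is non-zero. By Hurwitz's theorem, and since $Z(0)=1$, the function $Z$ has no zero in $|\lambda|<\varepsilon$. ∎

## 5 Ising, XY and Heisenberg models

### 5.1 The Lee–Yang property for vector spins

Fix $N\in\{1,2,3\}$, a finite set $\Lambda$ and couplings $J_{xy}\ge0$. The spins $S_x$ lie on the unit sphere of $\mathbb R^N$. Their joint law has density proportional to $\exp(\sum_{\{x,y\}}J_{xy}S_x\cdot S_y)$ with respect to the uniform measure. The two-point function is $G(x,y)=\mathbb E[S_x^1S_y^1]$.

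Let $\mathcal U$ be $\{0\}$, $\{e_2,-e_2\}$ or $\{e_2,-e_2,e_3\}$, according as $N=1$, $2$ or $3$. Set

$$\psi_{x,u}=iS_x^1+u\cdot S_x,\qquad F(y)=\mathbb E\Big[\exp\sum_{(x,u)\in\Lambda\times\mathcal U}y_{x,u}\psi_{x,u}\Big].$$

Each $S_x^\alpha$ is a linear combination of the $\psi_{x,u}$, with coefficients whose moduli sum to at most $2$. By $O(N)$-invariance, $F$ is real on real points, and

$$c_{(x,u),(y,v)}=(1-u\cdot v)\,G(x,y).\tag{12}$$

The next statement is a form of the theorems of Lee–Yang, Asano, Dunlop and Lieb–Sokal [LY52, Asa70, Dun79, LS81]. We recall their arguments, since we need approximation by polynomials.

**Proposition 15.** *The function $F$ belongs to $\mathcal{LP}(\Lambda\times\mathcal U)$. In particular, by Lemma 3, $(S_x^1)_{x\in\Lambda}$ is a Lee–Yang family.*

*Proof.* Suppose first that $N\le2$. When $J=0$, $F$ is a product of factors $\cos y$, or of Bessel functions $J_0(2\sqrt{yy'})=\prod_k(1-4yy'/j_k^2)$ with $j_k$ real. These belong to $\mathcal{LP}$. Moreover, $S_x\cdot S_y$ equals $-\psi_{x,0}\psi_{y,0}$ or $-\frac12\sum_u\psi_{x,u}\psi_{y,-u}$. The interaction therefore acts as a limit of products of operators $1-t\,\partial_j\partial_k$ with $t\ge0$. These operators preserve stability [LS81].

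Suppose now that $N=3$. Place $k$ copies of $\mathbb C^2$ at each site, with Pauli matrices $\boldsymbol\sigma$ chosen so that $Q=-\sigma^1=\mathrm{diag}(1,-1)$. Let $\mathbf S_x$ be the average of the $k$ vectors $\boldsymbol\sigma$ at $x$, and let $\Pi$ be the projection on the tensors that are symmetric at each site. Set

$$\varrho=\Pi\,e^{\sum J_{xy}\mathbf S_x\cdot\mathbf S_y},\qquad M_x=e^{Q/k^2}\prod_{u\in\mathcal U}e^{y_{x,u}(i\sigma^1+u\cdot\boldsymbol\sigma)/k},\qquad P_k(y)=\mathrm{Tr}\Big(\varrho\bigotimes_xM_x^{\otimes k}\Big).$$

Since $(i\sigma^1+u\cdot\boldsymbol\sigma)^2=0$, the function $P_k$ is a polynomial. On the range of $\Pi$, normalized traces of monomials in the $\mathbf S^\alpha_x$ converge to the corresponding integrals over spheres [Lie73]. These operators have norm at most $1$, so $P_k/P_k(0)\to F$ locally uniformly. By the Hermite–Biehler theorem, taking the real parts of the coefficients of a stable polynomial gives a real stable polynomial or zero [Wag11]. It thus suffices to prove that $P_k$ is stable.

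We first claim that the multi-affine polynomial $\sum\varrho_{\alpha\beta}z^\alpha w^\beta$ has no zero in the open unit polydisc. This holds for the identity operator, whose polynomial is $\prod_j(1+z_jw_j)$. The property is preserved under multiplication by $1+t\tau$, where $t\ge0$ and $\tau$ is a transposition of two tensor factors. This is the partial symmetrization theorem of [BBL09], transported from the half-plane to the disc. Since $\boldsymbol\sigma\cdot\boldsymbol\sigma'=2\tau-1$, the operator $\varrho$ is a limit of positive multiples of products of such factors. The claim follows by Hurwitz's theorem.

Next, let $H=y(i\sigma^1+u\cdot\boldsymbol\sigma)$ with $y\in\mathbb H$. Then

$$QH+H^*Q=2\operatorname{Im}(y)\,\big(1-i\sigma^1(u\cdot\boldsymbol\sigma)\big)\ge0.$$

So $e^H$ preserves the cone $\{|v_1|\le|v_0|\}$. Consequently, when all the $y_{x,u}$ lie in $\mathbb H$, the Möbius map of $M_x$ sends the closed unit disc into the open one.

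Finally, let $B$ be a $2\times2$ matrix such that $(1,z)B(1,w)^{\mathsf T}\neq0$ on the open bidisc. Then $M_xB$ induces a map of the open disc into a compact subset of it, which has an attracting fixed point. The eigenvalues of $M_xB$ therefore have distinct moduli, and $\mathrm{Tr}(BM_x)\ne0$. Applying this to each pair $(z_j,w_j)$ in turn gives $P_k(y)\ne0$. ∎

### 5.2 The massive phase

**Theorem 16.** *Let $N\le3$ and let $\Lambda\subset\mathbb Z^d$ be finite. Assume that*

$$G(x,y)\le C_0\,e^{-m_0|x-y|}\qquad\text{for all }x,y\in\Lambda,\tag{13}$$

*with $m_0>0$. The following statements hold with constants that depend only on $d,C_0,m_0$ and on the parameters indicated.*

1. *The strong cluster property (10) holds for every $m\in(0,m_0/2)$.*
2. *For any $(p,R)$-observables, the Laplace transform of $S=\sum_{x\in\Delta}f_x$ has no zero in a disc of fixed radius $\varepsilon$. If $S$ is real and non-constant, then*

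$$d_{\rm Kol}\Big(\frac{S-\mathbb ES}{\sqrt{\mathrm{Var}\,S}},\mathcal N(0,1)\Big)\le\frac{K|\Delta|}{(\mathrm{Var}\,S)^{3/2}}.$$

3. *Let $J_{xy}=\beta\tilde J_{x-y}$ with $\tilde J\geq0$ of finite range. Suppose that (13) holds at $\beta=\beta_0$, with the same constants, along a sequence of cubes increasing to $\mathbb Z^d$. Add an external field $h\in\mathbb R^N$, and finitely many translation-invariant local polynomial interactions with coefficients $g$. Then the pressure $\lim|\Lambda|^{-1}\log Z_\Lambda$ is jointly analytic in $(\beta,h,g)$ near $(\beta_0,0,0)$.*

*Proof.* Choose $q<1$ with $qm_0/2>m$. Consider the submultiplicative norm

$$\|b\|_m=\max_{(x,u)}\sum_{(y,v)}|b_{(x,u),(y,v)}|\,e^{m|x-y|}.$$

By (12) and (13), the matrix $b$ of Theorem 10 satisfies $\|b\|_m\le D$ for a constant $D\geq1$. Then $\|\bar b\|_m\le2D$, so the weights $w$ are at most $2De^{-m|x-y|}$. Proposition 15, Theorem 10 and multilinearity give the first item.

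The zero-free disc is then given by Theorem 12. Since $|S|\le|\Delta|$, the Borel–Carathéodory inequality yields $|\log\mathbb Ee^{\lambda S}|\le2\varepsilon|\Delta|$ for $|\lambda|\le\varepsilon/2$. Hence $|\kappa^{(r)}(S)|\le2\varepsilon|\Delta|\,r!\,(2/\varepsilon)^r$, and (1) applies.

For the last item, the ratio $Z_\Lambda(\beta,h,g)/Z_\Lambda(\beta_0,0,0)$ has the form considered in Theorem 12. It has no zero in a complex polydisc independent of $\Lambda$, and its modulus there is at most $e^{\varepsilon|\Lambda|}$. Its normalized logarithms are therefore locally uniformly bounded. They converge for real parameters, so Vitali's theorem concludes the proof. ∎

**Remark 17.** For the nearest-neighbour Ising and XY models, (13) holds uniformly in $\Lambda$ whenever the susceptibility is finite [Sim80, AS80]. For the Ising model, this means all $\beta<\beta_c$ [ABF87]. The first two items pass to any infinite-volume limit of the measures.

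### 5.3 The Yang–Lee edge of the planar Ising model

Consider the nearest-neighbour Ising model on $\Lambda_n=\{-n,\dots,n\}^2$, with free boundary conditions and weight $\exp(\beta\sum\sigma_x\sigma_y+h\sum\sigma_x)$. Let $\theta_n(\beta)$ be the smallest modulus of a zero of its partition function in the variable $h$. Write $M_\Delta=\sum_{x\in\Delta}\sigma_x$.

**Theorem 18.** *There are absolute constants $c,C>0$ such that, for $\beta_c/2\le\beta<\beta_c$,*

$$c\,(\beta_c-\beta)^{15/8}\le\inf_n\theta_n(\beta)\le\limsup_{n\to\infty}\theta_n(\beta)\le C\,(\beta_c-\beta)^{15/8}.$$

*Moreover, under the infinite-volume measure in zero field, every square $\Delta$ satisfies*

$$d_{\rm Kol}\Big(\frac{M_\Delta}{\sqrt{\mathrm{Var}\,M_\Delta}},\mathcal N(0,1)\Big)\le\frac{C}{(\beta_c-\beta)\sqrt{|\Delta|}}.$$

*Proof.* Put $\delta=\beta_c-\beta$. Let $G_\beta(x)$ be the infinite-volume two-point function, and let $g_\beta(k)=G_\beta((k,0))$. Besides the Griffiths inequalities, we use the following known facts.

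- One has $G_\beta(x)\le g_\beta(|x|)$ [MM77].
- One has $g_\beta(k)=\int\lambda^k\,d\nu(\lambda)$ for a positive measure $\nu$ on $[0,1]$; see [AD21].
- One has $g_{\beta_c}(k)\le C(1+k)^{-1/4}$, and $-\lim\frac1k\log g_\beta(k)=-\log\tanh\beta-2\beta\ge c\delta$ [MW73].
- The susceptibility $\chi=\sum_xG_\beta(x)$ is at least $c\,\delta^{-7/4}$ [WMTB76, DM22].
- The magnetization at $\beta_c$ in a field $h>0$ is at most $Ch^{1/15}$ [CGN14].

The measure $\nu$ is supported in $[0,e^{-c\delta}]$. So $g_\beta(k)\le e^{-c\delta k/2}g_{\beta_c}(\lfloor k/2\rfloor)$, and

$$G_\beta(x)\le C(1+|x|)^{-1/4}e^{-c\delta|x|},\qquad D:=\sum_x\sqrt{G_\beta(x)}\le C\delta^{-15/8}.\tag{14}$$

The finite-volume covariances are at most $G_\beta$, and the zeroes in $h$ are purely imaginary. Theorem 6(1) therefore gives $\theta_n\ge1/D$, which is the lower bound.

For the upper bound, apply the factorization (6) to $M_{\Lambda_n}$, and take the real field $h=\theta_n=\min_k\alpha_k$. The mean magnetization in this field is

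$$2bh+\sum_k\frac{2h}{h^2+\alpha_k^2}\ge\frac h2\,\mathrm{Var}(M_{\Lambda_n}),$$

where the variance is taken in zero field. By the Griffiths inequalities, the mean is also at most $C|\Lambda_n|h^{1/15}$, and $\mathrm{Var}(M_{\Lambda_n})/|\Lambda_n|\to\chi$. Hence

$$\limsup_n\theta_n^{14/15}\le C/\chi\le C\delta^{7/4},$$

which is the upper bound.

Finally, by (14) and the lower bound on $\chi$, there is a constant $K\geq1$ such that $\sum_{|x|\le K/\delta}G_\beta(x)\ge\chi/2$. If the side of $\Delta$ is at least $8K/\delta$, it follows that

$$\mathrm{Var}(M_\Delta)\ge|\Delta|\chi/8\ge c\,|\Delta|\,\delta^{-7/4}.$$

The spins in $\Delta$ form a Lee–Yang family, as a limit of such families. Corollary 7 and (14) then give the stated estimate. For smaller squares the estimate is trivial once $C$ is large enough. ∎
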